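\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\ED}{ED}
\DeclareMathOperator{\SURJ}{SURJ}
\DeclareMathOperator{\OR}{OR}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\surj}{surj}
\DeclareMathOperator{\wdeg}{wdeg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\E}{\mathbf{E}}
\newcommand{\zoo}{\{0,1\}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\iu}{\mathbf{i}}

\begin{document}

\title{The Approximate Degree of $k$-Element Distinctness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{approximate degree} of a Boolean function measures how large the
degree of a real polynomial must be if it is to stay within $1/3$ of the
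function on every input. In \emph{Algorithmic Polynomials} (2018), Sherstov
constructed approximating polynomials for several basic problems. We
strengthen three of his upper bounds to characterizations. For every fixed
$k$, the approximate degree is:
\begin{itemize}
\item $\Theta\bigl(n^{\frac34-\frac1{4(2^k-1)}}\bigr)$ for $k$-element
distinctness;
\item $\Theta(n^{\frac{k}{k+1}})$ for the hardest $k$-DNF formula on inputs
of Hamming weight at most $n$;
\item $\Theta(n^{3/4})$ for surjectivity with range size $\lfloor n/2\rfloor$.
\end{itemize}
No logarithmic factors are lost, and the bounds are also tight as functions
of the error and, for $k$-element distinctness, of every range size. For
$k$-element distinctness, the earlier bounds differed by a polynomial factor
for all $k\geq3$; for $k=3$, the lower bound rises from $n^{2/3}$ to
$n^{5/7}$. The recent tight bound on the quantum query complexity of that
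problem follows as a corollary. Our main tool is a degree reduction theorem
for bounded polynomials in the moments of a distribution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a function $f\colon X\to\zoo$ on a finite subset $X$ of Euclidean space,
let $\deg_\epsilon(f)$ denote the least degree of a real polynomial that
differs from $f$ by at most $\epsilon$ everywhere on $X$. This is the
\emph{$\epsilon$-approximate degree} of Nisan and Szegedy~\cite{NS}. Beals et
al.~\cite{BBCMW} showed that it is at most twice the $\epsilon$-error quantum
query complexity of $f$. Hence a lower bound for polynomials is also a lower
bound for quantum algorithms. The converse fails, even for natural problems.
Sherstov~\cite{She18} showed that surjectivity, which requires $\Theta(n)$
quantum queries, has approximate degree $O(n^{3/4})$.

The same paper gives explicit approximants for $k$-element distinctness and
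for $k$-DNF formulas. Their degrees match the best quantum algorithms, and
the example of surjectivity raises the question of whether polynomials can do
better for these problems too. We show that they cannot. In each theorem
below, the upper bound is Sherstov's and the lower bound is the contribution
of this paper.

\subsection{$k$-Element distinctness}

Given a list of $n$ items from a range of size $r$, the problem asks whether
every item occurs fewer than $k$ times. Write $\zoo^N_{\leq n}$ for the
$N$-bit strings of Hamming weight at most $n$. As in~\cite{She18}, let
$\ED_{n,r,k}\colon\zoo^{n\times r}_{\leq n}\to\zoo$ equal $1$ on those
matrices whose column sums are all less than $k$. Lists correspond to the
matrices with a single $1$ in each row.

For $r=n$, Belovs's quantum algorithm~\cite{Bel12} and Sherstov's
construction both give degree $O(n^{3/4-1/(4(2^k-1))})$. The lower bound
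$\Omega(n^{2/3})$ of Aaronson and Shi~\cite{AS}, extended to small ranges by
Ambainis~\cite{Amb05} and Kutin~\cite{Kut}, is tight for $k=2$. Sherstov and
Thaler~\cite{ST} determined the dependence on $\epsilon$ in that case. For
larger $k$, Bun, Kothari, and Thaler~\cite{BKT} proved a lower bound of
$\tilde\Omega(n^{3/4-1/(2k)})$, which Mande, Thaler, and Zhu~\cite{MTZ}
improved to $\tilde\Omega(n^{3/4-1/(4k)})$. To our knowledge, these are the
strongest previous lower bounds on the approximate degree. They leave a
polynomial gap for every $k\geq3$.

The quantum query complexity was settled in 2026. Belovs~\cite{Bel26} proved
that his algorithm is optimal, and Ambainis, Kokainis, and Vihrovs~\cite{AKV}
found a simpler proof that covers all $r\geq n$. Both arguments follow the
state of an algorithm from one query to the next, so they do not apply to an
arbitrary polynomial. Kayal, Magniez, Sen, and Szab\'o~\cite{KMSS} combined
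the polynomial method with a hybrid argument to obtain the tight quantum
bound $\Omega(n^{1/2-1/(2(2^k-1))})$ for the property testing version of the
problem. We determine the approximate degree for all $n,r,$ and $\epsilon$.

\begin{thm}[$k$-element distinctness]\label{thm:ed}
Fix $k\geq1$ and put $\alpha=\frac1{4(1-2^{-k})}$. For all $n\geq k$,
$r\geq1$, and $e^{-n}\leq\epsilon\leq1/3$,
\[
\deg_\epsilon(\ED_{n,r,k})=\Theta\left(\sqrt n\,\min\{n,r\}^{\frac12-\alpha}
\Bigl(\ln\frac1\epsilon\Bigr)^{\alpha}+\sqrt{n\ln\frac1\epsilon}\right).
\]
In particular,
$\deg_{1/3}(\ED_{n,n,k})=\Theta\bigl(n^{\frac34-\frac1{4(2^k-1)}}\bigr)$.
\end{thm}

\noindent The upper bound is~\cite[Theorem~6.1]{She18}. For $k\geq2$ and
$r\geq n$, the theorem remains true when the domain is restricted to lists
(Proposition~\ref{prop:lists}). It therefore implies the quantum lower bound
of~\cite{Bel26,AKV}.

\subsection{$k$-DNF and $k$-CNF formulas}

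By~\cite[Theorem~5.1]{She18}, every $k$-DNF or $k$-CNF formula on
$\zoo^N_{\leq n}$ has $\epsilon$-approximate degree
$O(n^{k/(k+1)}\ln^{1/(k+1)}(1/\epsilon))$, however large $N$ is. Belovs and
\v Spalek~\cite{BS} showed that the exponent $k/(k+1)$ is optimal for quantum
algorithms. For polynomials, OR and element distinctness show that it is
optimal when $k\leq2$, and Sherstov~\cite{She22} proved that the correct
exponent tends to $1$ as $k$ grows. We find the exponent for each $k$.

\begin{thm}[$k$-DNF and $k$-CNF formulas]\label{thm:dnf}
Fix $k\geq1$. For every $n\geq k$, there are an integer $N$ and a monotone
$k$-DNF formula $f\colon\zoo^N_{\leq n}\to\zoo$ such that for all
$e^{-n}\leq\epsilon\leq1/3$,
\[
\deg_\epsilon(f)=\Theta\left(n^{\frac k{k+1}}
\Bigl(\ln\frac1\epsilon\Bigr)^{\frac1{k+1}}\right).
\]
The same holds for the $k$-CNF formula $1-f$.
\end{thm}

\noindent For $k\geq2$, our formula has exponentially many variables, whereas
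the result of~\cite{She22} holds with $N=n$. We do not settle the case $N=n$,
nor the approximate degree of $k$-subset sum.

\subsection{Surjectivity}

Let $\SURJ_{n,r}\colon\zoo^{n\times r}_{\leq n}\to\zoo$ equal $1$ on the
matrices with no zero column. The upper bound of~\cite[Theorem~7.1]{She18}
was shown to be tight up to logarithmic factors by Bun, Kothari, and
Thaler~\cite{BKT} for constant error, and by Sherstov and Thaler~\cite{ST}
for small error. We remove those factors.

\begin{thm}[Surjectivity]\label{thm:surj}
Fix $0<\rho<1$. For all $1\leq r\leq(1-\rho)n$ and
$e^{-n}\leq\epsilon\leq1/3$,
\[
\deg_\epsilon(\SURJ_{n,r})=\Theta\left(\sqrt n
\Bigl(r\ln\frac1\epsilon\Bigr)^{1/4}+\sqrt{n\ln\frac1\epsilon}\right).
\]
\end{thm}

\subsection{Our techniques}

Each proof converts an approximant for the function of interest into a
univariate approximant for a large power of $1-s$. The degree needed for the
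latter task is classical.

\subsubsection*{Reduction theorem.}
Draw the column sums independently from a distribution $G$. The expectation
of a degree-$d$ approximant is then a polynomial in the moments of $G$, and it
has degree at most $d$ when the $j$th moment is given weight $j$. This polynomial is
bounded on a large family of distributions, which includes some with mean as
large as a parameter $m$. We prove that on distributions with mean at most $1$
and sufficiently light tails, all terms of weight beyond roughly $d/\sqrt m$
can be discarded. A distribution with mean $1$ is in turn specified by an
arbitrary distribution, obtained from it by size-biasing. The truncated
polynomial is thus an object of the original kind, and the step can be
repeated.

\subsubsection*{$k$-Element distinctness.}
Each application of the reduction theorem fixes one more moment. After $k$
applications, a single parameter remains, the probability that a column has
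sum $k$. For $r=\Theta(n)$, the degree has by then dropped to about
$n(d/n)^{2-2^{1-k}}$. This must be $\Omega(\sqrt n)$, which gives
Theorem~\ref{thm:ed}.

\subsubsection*{$k$-DNF formulas and surjectivity.}
For Theorem~\ref{thm:dnf}, we secret-share each edge of a random hypergraph
among its vertices. A coloring argument shows that the expectation of an
approximant is close to a polynomial of degree $O(d)$ in the edge probability,
as long as that probability is at most $d^{1-k}$. For Theorem~\ref{thm:surj},
we move $G$ in a direction that leaves its first $\Omega(n/d)$ moments fixed.

\subsubsection*{Relation to earlier methods.}
Averaging over a polynomially parametrized family of inputs goes back
to~\cite{MP,AS}. Frequency distributions with matching moments come from
Raskhodnikova et al.~\cite{RRSS}, and~\cite{KMSS} uses independent frequencies
of this kind in the polynomial method. The exponents $2-2^{1-j}$ occur in the
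quantum analyses of~\cite{LZ,Bel26,AKV,KMSS}, and our recursion runs the one
in~\cite[Section~6]{She18} in reverse. Witnesses whose proper subsets look
uniformly random are used in~\cite{BS,BR}. The signed measure in
Section~\ref{sec:surj} is a variant of those in~\cite{Spa,BT,BKT}. The new
ingredients are Theorem~\ref{thm:reduction} and Lemma~\ref{lem:local}.

\section{Preliminaries}

\subsection{Notation}

We write $\NN=\{0,1,2,\dots\}$, $[n]=\{1,\dots,n\}$, and $\iu=\sqrt{-1}$. For
$z\in\NN^r$, put $|z|=z_1+\dots+z_r$, and let $\NN^r_{\leq n}$ be the set of
$z$ with $|z|\leq n$. Asymptotic notation hides constants that depend only on
$k$ or, for surjectivity, on $\rho$.

\subsection{Approximate degree}\label{sec:adeg}

We usually write the error as $\epsilon=e^{-\Delta}$. Buhrman et
al.~\cite{BCWZ} proved that
\begin{equation}\label{eq:or}
\deg_{e^{-\Delta}}(\OR_n)=\Omega\bigl(\sqrt{n\min\{\Delta,n\}}\bigr),
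\qquad\Delta\geq\ln3.
\end{equation}
In proving Theorems~\ref{thm:ed}--\ref{thm:surj}, we may assume that $n$ and
$\Delta$ exceed any given constants. For bounded $n$, the claims say only that
the functions are nonconstant. For bounded $\Delta$, standard error reduction
replaces $\Delta$ by any larger constant and multiplies the degree by $O(1)$.

\subsection{Symmetrization}

Define $\ed_k,\surj\colon\NN^r\to\zoo$ as the indicators of $\max_jz_j<k$ and
$\min_jz_j\geq1$, respectively. Averaging a polynomial on $\zoo^{n\times r}$
over independent permutations of each column gives a polynomial of no larger
degree in the column sums~\cite{MP},~\cite[Proposition~2.4]{She18}. An
approximant for $\ED_{n,r,k}$ or $\SURJ_{n,r}$ therefore yields one for
$\ed_k$ or $\surj$ on $\NN^r_{\leq n}$, with no increase in degree or error.

\subsection{Growth of polynomials}

The first fact controls an approximant outside its domain.

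\begin{fact}\label{fact:extrapolation}
Let $1\leq d\leq n$ be integers and $q$ a real polynomial of degree at most
$d$. For all $z\in\NN^r$ with $|z|>n$,
\[
|q(z)|\leq e^{3d|z|/n}\max_{z'\in\NN^r_{\leq n}}|q(z')|.
\]
\end{fact}

\begin{proof}
By~\cite[Lemma~2.11]{She18}, a polynomial $p$ of degree at most $d$ in $N>n$
variables satisfies
\[
|p(1^N)|\leq2^d\binom{\lceil N/\lfloor n/d\rfloor\rceil}{d}
\max_{x\in\zoo^N_{\leq n}}|p(x)|.
\]
Take $N=|z|$, split the variables into blocks of sizes $z_1,\dots,z_r$, and
let $p$ be $q$ applied to the block sums. Since
$\lceil N/\lfloor n/d\rfloor\rceil\leq3dN/n$, the factor in front of the
maximum is at most $(6eN/n)^d\leq e^{3dN/n}$.
\end{proof}

\begin{fact}[Bernstein]\label{fact:growth}
Let $|\zeta|\geq1$.
\begin{enumerate}
\item[(i)] If $p(w)=\sum_{|j|\leq D}p_jw^j$ has modulus at most $1$ on the
unit circle, then $|p(\zeta)|\leq|\zeta|^D$.
\item[(ii)] If a polynomial $p$ of degree at most $D$ has modulus at most $1$
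on $[-1,1]$, then $|p(\frac12(\zeta+\zeta^{-1}))|\leq|\zeta|^D$. In
particular, $|p(\iu u)|\leq e^{Du}$ for $u\geq0$.
\end{enumerate}
\end{fact}

\begin{proof}
For (i), apply the maximum principle to $w^{-D}p(w)$ outside the unit disc.
For (ii), apply (i) to $p(\frac12(w+w^{-1}))$. The last claim is the case
$\zeta=\iu(u+\sqrt{1+u^2})$, for which $|\zeta|\leq e^u$.
\end{proof}

All three lower bounds end with the following classical estimate; compare
Newman and Rivlin~\cite{NR}.

\begin{lem}\label{lem:power}
Let $0<\gamma\leq1$ and $\Delta\geq6$, and let $R$ be an integer with
$\gamma R\geq2\Delta$. If a polynomial $p$ satisfies
$|p(s)-(1-s)^R|\leq e^{-\Delta/2}$ on $[0,\gamma]$, then
$\deg p\geq\frac19\sqrt{\gamma R\Delta}$.
\end{lem}

\begin{proof}
Put $u=\sqrt{\Delta/(2\gamma R)}\leq1/2$. Then $|p|\leq2e^{-\Delta/2}$ on
$[\gamma u^2,\gamma]$, while $|p(0)|\geq1/2$. The decreasing affine map of this
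interval onto $[-1,1]$ sends $0$ to $\frac12(\zeta+\zeta^{-1})$, where
$\zeta=\frac{1+u}{1-u}\leq e^{3u}$. By Fact~\ref{fact:growth}(ii),
$3u\deg p\geq\Delta/2-\ln4\geq\Delta/4$. Thus
$\deg p\geq\frac{\sqrt2}{12}\sqrt{\gamma R\Delta}$.
\end{proof}

\subsection{Generating functions}

We identify a sequence $h\colon\NN\to\mathbb C$ with its generating function
$H$, and for $\theta>0$ we define a norm:
\[
H(y)=\sum_{z\geq0}h(z)(1+y)^z,\qquad
\|H\|_\theta=\sum_{z\geq0}|h(z)|(1+\theta)^z.
\]
The norm is submultiplicative. When it is finite, $H$ is analytic for
$|1+y|<1+\theta$ and has a Taylor expansion
\[
H(y)=\sum_{j\geq0}b_jy^j,\qquad b_j=\sum_zh(z)\binom zj.
\]
To keep the two expansions apart, we call $h(z)$ the \emph{masses} of $H$ and
$b_j$ its \emph{moments}.

We say that $H$ is \emph{nonnegative} if its masses are. In that case, $H$ is
nonnegative and nondecreasing on $[-1,\theta]$, its moments are nonnegative,
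and
\begin{equation}\label{eq:nonneg}
\|H\|_\theta=H(\theta)=\sum_jb_j\theta^j.
\end{equation}
A \emph{distribution} is a nonnegative $H$ with $H(0)=1$. For example,
$e^{\lambda y}$ is the Poisson distribution with mean $\lambda\geq0$. For
$m>0$, let
\[
\PP(\theta,m)=\{G:G\text{ is a distribution and }\|G\|_\theta\leq e^{\theta m}\}.
\]

\subsection{Moment polynomials}

A \emph{moment polynomial} is a real polynomial $F$ in variables
$a_1,a_2,\dots$. Its \emph{weighted degree} $\wdeg F$ is its degree when $a_j$
has weight $j$. For any formal power series $G=1+\sum_{j\geq1}a_jy^j$ with
complex coefficients, we write $F(G)=F(a_1,a_2,\dots)$. If $\phi$ is a
$[0,1]$-valued function on distributions, let
\[
\wdeg_\delta(\phi;\theta,m)=\min\{\wdeg F:|F(G)-\phi(G)|\leq\delta
\text{ for all }G\in\PP(\theta,m)\}.
\]
This quantity is related to approximate degree as follows.

\begin{lem}[Averaging lemma]\label{lem:averaging}
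Let $f\colon\NN^r\to\zoo$, and put $\phi(G)=\E f(Z_1,\dots,Z_r)$, where the
$Z_j$ are independent with distribution $G$. Let $d$ be an integer with
$1\leq d\leq n/12$. Suppose that a polynomial $q$ of degree at most $d$
approximates $f$ on $\NN^r_{\leq n}$ within $\epsilon\leq1/3$. Then
\[
\wdeg_{\epsilon+e^{-d}}\Bigl(\phi;\frac{12d}n,\frac n{12r}\Bigr)\leq d.
\]
\end{lem}

\begin{proof}
Write $q$ as a linear combination of products
$\prod_j\binom{z_j}{\ell_j}$ with $\sum_j\ell_j\leq d$. Such a product has
expectation $\prod_ja_{\ell_j}$, where $a_0=1,a_1,\dots$ are the moments of
$G$. Hence $F(G)=\E q(Z)$ is a moment polynomial of weighted degree at most
$d$.

Put $\theta=12d/n\leq1$, so that $1+\theta\geq e^{6d/n}$. For $|z|>n$,
Fact~\ref{fact:extrapolation} gives
\[
|q(z)-f(z)|\leq\tfrac43e^{3d|z|/n}+1\leq e^{4d|z|/n}
\leq e^{-2d}(1+\theta)^{|z|}.
\]
Every $G\in\PP(\theta,n/(12r))$ therefore satisfies
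$|F(G)-\phi(G)|\leq\epsilon+e^{-2d}\|G\|_\theta^r\leq\epsilon+e^{-d}$.
\end{proof}

\section{The reduction theorem}

Define an operator $J$ on generating functions, and likewise on formal power
series, by
\[
(JH)(y)=1+\int_0^yH(u)\,du.
\]
If $H$ has masses $h(z)$ and moments $b_j$, then $JH$ has mass $h(z-1)/z$ at
each $z\geq1$, and its $j$th moment is $b_{j-1}/j$ for $j\geq1$. Its masses sum
to $1$, and its mass at $0$ is $1-\int_{-1}^0H$. Consequently,
\begin{equation}\label{eq:J}
H\text{ nonnegative and }\int_{-1}^0H\leq1
\quad\Longrightarrow\quad JH\text{ is a distribution.}
\end{equation}
This applies to every nonnegative $H$ with $H(0)\leq1$, and in particular to
every distribution. The goal of this section is to show that composing with
$J$ lowers the weighted degree.

\begin{thm}[Reduction theorem]\label{thm:reduction}
Let $\phi$ be a $[0,1]$-valued function on distributions. Suppose that
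$\wdeg_\delta(\phi;\theta,m)\leq d$, where $\theta>0$, $m\geq576$, and
$0<\delta\leq1$. For $\Delta>0$, put
\[
\theta'=e\theta\sqrt m,\qquad d'=\frac{57d}{\sqrt m}+\Delta,\qquad
\delta'=\delta+4e^{-\Delta}.
\]
Then:
\begin{enumerate}
\item[(i)] $\wdeg_{\delta'}(\phi\circ J;\theta',1/\theta')\leq d'$;
\item[(ii)] the function $s\mapsto\phi(1+sy)$ is approximated on $[0,1]$
within $\delta'$ by a polynomial of degree at most $d'$.
\end{enumerate}
\end{thm}

\subsection{Proof strategy}

Write $F=\sum_\ell F_\ell$, where $F_\ell$ collects the monomials of weight
$\ell$. Then
\begin{equation}\label{eq:homog}
F(G(\zeta y))=\sum_\ell\zeta^\ell F_\ell(G).
\end{equation}
By Cauchy's estimate, the terms of high weight are negligible once we bound
the left-hand side by $\exp(O(d/\sqrt m))$ on the circle $|\zeta|=e$. The
difficulty is that $G(\zeta y)$ is not a distribution and need not even have
finite norm. We therefore extend the bound on $F$ in two stages: from
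distributions to complex masses, and from there to arbitrary power series
whose coefficients grow slowly enough.

\subsection{Complex masses}

The first stage passes a curve of low degree through the given point. A long
real segment of the curve consists of distributions.

\begin{lem}\label{lem:masses}
Let $F$ be a moment polynomial of weighted degree $d$ with $|F|\leq1$ on
$\PP(\theta,m)$. Then for every $H$ with $\|H\|_\theta<\infty$,
\[
|F(JH)|\leq\exp\left(4d\sqrt{\|H\|_\theta/m}\right).
\]
\end{lem}

\begin{proof}
Put $M=\|H\|_\theta$. If $M=0$, then $JH=1\in\PP(\theta,m)$ and we are done.
Suppose next that $0<M\leq m/4$. Let $h$ be the masses of $H$. For
$v\in\mathbb C$, let $K_v$ have masses
\[
\re h(z)+v\im h(z)+(1+v^2)|h(z)|,
\]
and define
\[
\lambda=\lambda(v)=2M(1+v^2),\qquad G_v=J(e^{\lambda y}K_v).
\]
At $v=\iu$, we have $\lambda=0$ and $K_v=H$. Thus $G_\iu=JH$.

The moments of $K_v$ have degree at most $2$ in $v$, and the $\ell$th moment
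of $e^{\lambda y}$ has degree $2\ell$. So the $j$th moment of $G_v$ has degree
at most $2j$, and $p(v)=F(G_v)$ is a polynomial of degree at most $2d$.

Now let $v$ be real. Since $|\re h+v\im h|\leq\sqrt{1+v^2}\,|h|$, the masses
of $K_v$ lie between $0$ and $2(1+v^2)|h(z)|$. Hence $K_v$ is nonnegative and
$K_v(u)\leq\lambda$ for $u\in[-1,\theta]$. The product $e^{\lambda y}K_v$ is
also nonnegative, and
\[
\int_{-1}^0e^{\lambda u}K_v(u)\,du\leq\int_{-1}^0\lambda e^{\lambda u}\,du\leq1.
\]
By~\eqref{eq:J}, $G_v$ is a distribution. Moreover,
\[
\|G_v\|_\theta=G_v(\theta)\leq1+\int_0^\theta\lambda e^{\lambda u}\,du
=e^{\theta\lambda}.
\]
Put $V=\sqrt{m/(4M)}\geq1$. For $v\in[-V,V]$, we have $\lambda\leq4MV^2=m$,
so $G_v\in\PP(\theta,m)$ and $|p(v)|\leq1$. By Fact~\ref{fact:growth}(ii),
\[
|F(JH)|=|p(\iu)|\leq e^{2d/V}=\exp(4d\sqrt{M/m}).
\]

It remains to treat $M>m/4$. The polynomial $\zeta\mapsto F(J(\zeta H))$ has
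degree at most $d$. By the case just proved, it is bounded by $e^{2d}$ on the
circle $|\zeta|=m/(4M)$. Fact~\ref{fact:growth}(i) and the inequality
$1+\ln t\leq t$ give
\[
|F(JH)|\leq e^{2d}(4M/m)^d=\exp\bigl(2d(1+\ln\sqrt{4M/m})\bigr)
\leq\exp(4d\sqrt{M/m}).\qedhere
\]
\end{proof}

\subsection{Arbitrary power series}

The second stage assumes a bound on the moments only. We deform the series
using a complex parameter $\tau$, in such a way that its norm is controlled
when $\tau$ lies on a certain circle that passes close to the origin. Jensen's
inequality then transfers the resulting bound to $\tau=0$.

\begin{lem}\label{lem:series}
Let $F$ be as in Lemma~\ref{lem:masses}, and let $\eta\geq24\theta$. If
$H=\sum_jb_jy^j$ is a formal power series with $\sum_j|b_j|\eta^j\leq B$, then
\[
|F(JH)|\leq\exp\left(\frac{24d\theta}\eta+12d\sqrt{\frac Bm}\right).
\]
\end{lem}

\begin{proof}
For $\tau\in\mathbb C$, define
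\[
H_\tau(y)=\frac1{1-\tau y}\sum_{j=0}^db_j\Bigl(\frac y{1-\tau y}\Bigr)^j,
\qquad p(\tau)=F(JH_\tau).
\]
The coefficient of $y^\ell$ in $H_\tau$ is a polynomial in $\tau$ of degree at
most $\ell$. Thus $p$ is a polynomial of degree at most $d$. Since $F$
involves only $a_1,\dots,a_d$, we have $p(0)=F(JH)$.

\medskip\noindent\textsc{Step 1: Norm estimates.}
Let $\tau=1/w$, where $\re w\geq2\theta$. The expansion
\[
\frac1{1-\tau y}=\frac w{1+w}\sum_{z\geq0}\Bigl(\frac{1+y}{1+w}\Bigr)^z
\]
and the identity $\frac y{1-\tau y}=w\bigl(\frac1{1-\tau y}-1\bigr)$ give
\begin{equation}\label{eq:norms}
\Bigl\|\frac1{1-\tau y}\Bigr\|_\theta=\frac{|w|}{|1+w|-1-\theta}
\leq\frac{2|w|}{\re w},\qquad
\Bigl\|\frac y{1-\tau y}\Bigr\|_\theta\leq\frac{3|w|^2}{\re w}.
\end{equation}

\medskip\noindent\textsc{Step 2: The circle.}
Put $\kappa=\eta/6$ and $\beta=1-12\theta/\eta\in[1/2,1)$. For
$0<|t|\leq\pi$, let $w=w(t)=\kappa(1-\beta e^{-\iu t})$. Then
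\begin{equation}\label{eq:circle}
\re w\geq2\theta,\qquad\frac{|w|^2}{\re w}\leq2\kappa,\qquad
\frac{|w|}{\re w}\leq\frac1{|\sin(t/2)|}\leq\frac\pi{|t|}.
\end{equation}
The first bound holds because $\kappa(1-\beta)=2\theta$. The second follows
from $1-2\beta\cos t+\beta^2\leq2(1-\beta\cos t)$. For the third, note that
\[
\frac{|\im w|}{\re w}=\frac{\beta|\sin t|}{1-\beta\cos t}
\leq\frac{|\sin t|}{1-\cos t}=|\cot(t/2)|.
\]
By~\eqref{eq:circle}, the two norms in~\eqref{eq:norms} are at most
$2\pi/|t|$ and $\eta$, respectively. Submultiplicativity gives
$\|H_{1/w(t)}\|_\theta\leq2\pi B/|t|$, and Lemma~\ref{lem:masses} yields
\begin{equation}\label{eq:oncircle}
\ln|p(1/w(t))|\leq4d\sqrt{\frac{2B}m}\sqrt{\frac\pi{|t|}}.
\end{equation}

\medskip\noindent\textsc{Step 3: Return to the origin.}
Since $\deg p\leq d$, the function
\[
g(\zeta)=(\zeta-\beta)^d\,p\Bigl(\frac\zeta{\kappa(\zeta-\beta)}\Bigr)
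\]
is a polynomial. It satisfies $|g(0)|=\beta^d|p(0)|$ and
$g(e^{\iu t})=(e^{\iu t}-\beta)^dp(1/w(t))$. We may assume $p(0)\neq0$.
By Jensen's inequality, $\ln|g(0)|$ is at most the average of
$\ln|g(e^{\iu t})|$ over $t\in[-\pi,\pi]$. On this interval,
$\ln|e^{\iu t}-\beta|$ has average $0$ and $\sqrt{\pi/|t|}$ has average $2$.
Hence~\eqref{eq:oncircle} gives
\[
\ln|p(0)|\leq d\ln\frac1\beta+8d\sqrt{\frac{2B}m}.
\]
Finally, $\ln(1/\beta)\leq2(1-\beta)=24\theta/\eta$ and $8\sqrt2<12$.
\end{proof}

\subsection{Proof of the reduction theorem}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Fix $F$ of weighted degree at most $d$ that approximates $\phi$ within
$\delta$ on $\PP(\theta,m)$. Then $|F|\leq2$ on that set. Let $H$ be any
nonnegative generating function with
\begin{equation}\label{eq:H}
H(0)\leq1,\qquad\|H\|_{\theta'}\leq e,
\end{equation}
and let $b_j$ be its moments. By~\eqref{eq:J}, $G=JH$ is a distribution.
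Since $\theta\leq\theta'$, we have $G(\theta)\leq1+e\theta\leq e^{\theta m}$.
Thus $G\in\PP(\theta,m)$.

Let $|\zeta|=e$ and $\eta=\theta\sqrt m\geq24\theta$. As formal power series,
$G(\zeta y)=J(\zeta H(\zeta y))$. By~\eqref{eq:nonneg}, the coefficients of
$\zeta H(\zeta y)$ satisfy
\[
\sum_j|\zeta^{j+1}b_j|\,\eta^j=e\|H\|_{\theta'}\leq e^2.
\]
Lemma~\ref{lem:series}, applied to $F/2$, now gives
\[
|F(G(\zeta y))|\leq2\exp\bigl((24+12e)d/\sqrt m\bigr)\leq2\exp(57d/\sqrt m).
\]
By~\eqref{eq:homog} and Cauchy's estimate,
$|F_\ell(G)|\leq2\exp(57d/\sqrt m-\ell)$. The terms with $\ell>d'$ therefore
contribute at most $2e^{-\Delta}/(1-e^{-1})\leq4e^{-\Delta}$. Writing
$F^*=\sum_{\ell\leq d'}F_\ell$, we conclude that
\[
|F^*(JH)-\phi(JH)|\leq\delta'
\]
for every nonnegative $H$ that obeys~\eqref{eq:H}.

Every $H\in\PP(\theta',1/\theta')$ obeys~\eqref{eq:H}. Substituting $a_1=1$
and $a_j=b_{j-1}/j$ for $j\geq2$ turns $F^*$ into a moment polynomial in
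$b_1,b_2,\dots$ of weighted degree at most $d'$. This proves (i). A constant
$H=s\in[0,1]$ also obeys~\eqref{eq:H}. Here $JH=1+sy$, and $F^*(1+sy)$ has
degree at most $d'$ in $s$. This proves (ii).
\end{proof}

\section{$k$-DNF and $k$-CNF formulas}

This section proves Theorem~\ref{thm:dnf}. The argument again truncates a
polynomial by bounding it at complex points, but it does not need the
reduction theorem.

\subsection{Local functions of hypergraphs}

A \emph{hypergraph} is a family $A\subseteq\binom{[n]}k$, and $V(A)$ denotes
the union of its edges. Every real function $q$ on hypergraphs has a unique
expansion $q(A)=\sum_{B\subseteq A}c_B$. Call $q$ \emph{$d$-local} if $c_B=0$
whenever $|V(B)|>d$. The $d$-local functions form a linear space. This space
contains every function that depends only on the edges inside a fixed set of
at most $d$ vertices. Put
\[
P_q(s)=\sum_Bc_Bs^{|B|}.
\]
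For $s\in[0,1]$, this is the expectation of $q(A)$ when each edge is present
independently with probability $s$. The degree of $P_q$ can be as large as
$\binom dk$, but $P_q$ grows slowly near the origin.

\begin{lem}\label{lem:local}
Let $d\geq1$ be an integer, and let $q$ be $d$-local with $|q|\leq2$. Then for
all $s\in\mathbb C$,
\[
|P_q(s)|\leq2\cdot56^d\exp(4|s|d^k).
\]
\end{lem}

\begin{proof}
Fix a coloring $\chi\colon[n]\to[2d]$ and a family
$K\subseteq\binom{[2d]}k$. Let $A_{\chi,K}$ consist of the $k$-subsets of
$[n]$ whose image under $\chi$ belongs to $K$. Define
\[
\Phi(\xi_1,\dots,\xi_{2d})=\sum_{B\subseteq A_{\chi,K}}c_B
\prod_{i\in V(B)}\xi_{\chi(i)},
\]
a polynomial of degree at most $d$. For $\xi\in[0,1]^{2d}$, keep each vertex
$i$ independently with probability $\xi_{\chi(i)}$. Then $\Phi(\xi)$ is the
expected value of $q$ on the subhypergraph of $A_{\chi,K}$ induced by the kept
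vertices. Thus $|\Phi|\leq2$ on $[0,1]^{2d}$.

We claim that every coefficient of $\Phi$ has modulus at most $2\cdot7^d$. By
Cauchy's estimate, it is enough to prove this bound for $|\Phi(\xi)|$ when
$|\xi_j|=1$ for all $j$. The real-linear map $w\mapsto(7w+\overline w/7)/4$
expands lengths by a factor of at least $12/7$, and $|\xi_j-\frac12|\leq3/2$.
So this map sends some $w_j$ with $|w_j|\leq1$ to $\xi_j-\frac12$. The curve
with coordinates $\frac12+\frac14(w_j\zeta+\overline{w_j}\zeta^{-1})$ lies in
$[0,1]^{2d}$ for $|\zeta|=1$ and equals $\xi$ at $\zeta=7$. The claim follows
from Fact~\ref{fact:growth}(i).

For $\ell\leq d$, let $\pi_\ell=\prod_{j=0}^{\ell-1}(1-\frac j{2d})\geq2^{-d}$.
This is the probability that a uniformly random coloring is injective on a
given set of size $\ell$. Define
\[
\Psi(\chi,K)=\sum_{\substack{B\subseteq A_{\chi,K},\ |V(B)|\leq d\\
\chi\text{ injective on }V(B)}}\frac{c_B}{\pi_{|V(B)|}}.
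\]
This is the sum of the coefficients of the multilinear monomials of $\Phi$,
each divided by $\pi_\ell$, where $\ell$ is the monomial's degree. There are
at most $4^d$ such monomials, so $|\Psi(\chi,K)|\leq2\cdot56^d$.

Put $M=\binom{2d}k\leq2d^k$. If $\chi$ is injective on $V(B)$, the condition
$B\subseteq A_{\chi,K}$ says that $K$ contains $|B|$ specified sets. The
weights $s^{|K|}(1-s)^{M-|K|}$ of all such $K$ sum to $s^{|B|}$. Averaging
over a uniformly random $\chi$, we obtain
\[
P_q(s)=\E_\chi\sum_Ks^{|K|}(1-s)^{M-|K|}\Psi(\chi,K).
\]
Therefore
$|P_q(s)|\leq2\cdot56^d(|s|+|1-s|)^M\leq2\cdot56^de^{2|s|M}$.
\end{proof}

\subsection{The formula}

A \emph{label} for a vertex $i\in[n]$ is a function $\sigma$ that assigns a
bit $\sigma(S)$ to every $S\in\binom{[n]}k$ containing $i$. Introduce a
variable $x_{i,\sigma}$ for each vertex and each of its labels, so that
$N=n2^{\binom{n-1}{k-1}}$. Define $f\colon\zoo^N_{\leq n}\to\zoo$ by
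\[
f(x)=\bigvee_{S\in\binom{[n]}k}\;
\bigvee_{\substack{(\sigma_i)_{i\in S}:\\\bigoplus_{i\in S}\sigma_i(S)=1}}\;
\bigwedge_{i\in S}x_{i,\sigma_i}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:dnf}]
Only the lower bound needs proof. Write $\epsilon=e^{-\Delta}$. By
Section~\ref{sec:adeg} and monotonicity in $\Delta$, we may assume
$6\leq\Delta\leq cn$ for a small constant $c=c(k)>0$. Put
$d=\max\{\deg_\epsilon(f),\lceil\Delta\rceil\}$. We may assume $d\leq n$,
since otherwise $\deg_\epsilon(f)>n$. Let $p$ be an $\epsilon$-approximant for
$1-f$ of degree at most $d$.

Given a hypergraph $A$, choose labels $\sigma_1,\dots,\sigma_n$ as follows.
Independently for each $S$, the $k$ bits $(\sigma_i(S))_{i\in S}$ are uniform
subject to having odd parity if $S\in A$, and even parity otherwise. Set the
$n$ variables $x_{i,\sigma_i}$ to $1$ and the others to $0$. Then $f(x)=0$ if
and only if $A=\varnothing$. Hence $q(A)=\E p(x)$ is within $\epsilon$ of the
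indicator of $A=\varnothing$, and
\begin{equation}\label{eq:Pq}
\bigl|P_q(s)-(1-s)^{\binom nk}\bigr|\leq e^{-\Delta},\qquad0\leq s\leq1.
\end{equation}
A monomial of $p$ depends on the labels of a set $T$ of at most $d$ vertices.
For $S\not\subseteq T$, the bits $(\sigma_i(S))_{i\in S\cap T}$ are uniform
whether or not $S\in A$. The expectation of the monomial thus depends only on
the edges inside $T$, and so $q$ is $d$-local.

Put $\gamma=d^{1-k}$. By Lemma~\ref{lem:local}, $|P_q|\leq2e^{15d}$ on the
circle $|s|=e\gamma$. By Cauchy's estimate, the term of degree $\ell$ in $P_q$
has modulus at most $2e^{15d-\ell}$ on $[0,\gamma]$. Dropping the terms of
degree above $16d$ changes $P_q$ on this interval by at most
$4e^{-d}\leq4e^{-\Delta}$. In view of~\eqref{eq:Pq}, the truncation
approximates $(1-s)^{\binom nk}$ on $[0,\gamma]$ within
$5e^{-\Delta}\leq e^{-\Delta/2}$. Also,
$\gamma\binom nk\geq n/k^k\geq2\Delta$ for small $c$. Lemma~\ref{lem:power}
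gives $16d\geq\frac19\sqrt{d^{1-k}\binom nk\Delta}$, that is,
\[
d^{k+1}\geq\frac\Delta{144^2}\binom nk.
\]
For small $c$, the right-hand side exceeds $\lceil\Delta\rceil^{k+1}$. Thus
$d=\deg_\epsilon(f)$, and the theorem follows.
\end{proof}

\section{$k$-Element distinctness}

We now prove Theorem~\ref{thm:ed}. The hard distributions for a column sum are
\[
G_s=J^{k-1}(1+sy)=\sum_{j=0}^{k-1}\frac{y^j}{j!}+s\,\frac{y^k}{k!},
\qquad0\leq s\leq1.
\]
By~\eqref{eq:J}, $G_s$ is a distribution. It is supported on $\{0,\dots,k\}$,
and its mass at $k$ is the coefficient of $y^k$, namely $s/k!$. Let
$\phi(G)=\E\ed_k(Z_1,\dots,Z_r)$, as in Lemma~\ref{lem:averaging}. Then
\begin{equation}\label{eq:phiGs}
\phi(G_s)=\Bigl(1-\frac s{k!}\Bigr)^r.
\end{equation}

\subsection{Iterating the reduction}

\begin{lem}\label{lem:iterate}
Let $\Delta\geq6k$ and $1\leq r\leq n/6912$. Let $d\geq\Delta$ be an integer
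such that
\[
\deg_{e^{-\Delta}}(\ED_{n,r,k})\leq d,\qquad
\nu:=\frac d{\sqrt{nr}}\leq362^{-2^k}.
\]
Then $(1-s)^r$ is approximated on $[0,1/k!]$ within $e^{-\Delta/2}$ by a
polynomial of degree at most $200^kr\nu^{2-2^{1-k}}+2\Delta$.
\end{lem}

\begin{proof}
Put $\delta_j=(4j+2)e^{-\Delta}$, and note that
$\delta_j\leq e^{-\Delta/2}$ for $j\leq k$. Define
\begin{align*}
\theta_0&=\frac{12d}n,&m_0&=\frac n{12r},&d_0&=d,\\
\theta_{j+1}&=e\theta_j\sqrt{m_j},&m_{j+1}&=\frac1{\theta_{j+1}},&
d_{j+1}&=\frac{57d_j}{\sqrt{m_j}}+\Delta.
\end{align*}
We first solve this recurrence. We have $\theta_1=e\sqrt{12}\,\nu\leq10\nu$,
and $\theta_{j+1}=e\sqrt{\theta_j}$ for $j\geq1$. Since $e\sqrt{10}<10$,
induction gives $\theta_j\leq10\nu^{2^{1-j}}$ for $j\geq1$. Therefore
\begin{equation}\label{eq:ratio}
\frac{57}{\sqrt{m_j}}\leq181\,\nu^{2^{-j}}\leq\frac12,\qquad1\leq j\leq k.
\end{equation}
In particular, $m_j\geq576$ for these $j$, and $m_0\geq576$ by hypothesis.
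Next, $d_1=57\sqrt{12}\,r\nu+\Delta\leq200r\nu+\Delta$. By~\eqref{eq:ratio}
and induction,
\[
d_j\leq200^jr\nu^{2-2^{1-j}}+2\Delta,\qquad1\leq j\leq k.
\]

Since $d\leq\nu n\leq n/12$, symmetrization and Lemma~\ref{lem:averaging} give
the case $j=0$ of
\[
\wdeg_{\delta_j}(\phi\circ J^j;\theta_j,m_j)\leq d_j,\qquad0\leq j\leq k-1.
\]
Each remaining case follows from the previous one by
Theorem~\ref{thm:reduction}(i). Now apply Theorem~\ref{thm:reduction}(ii) to
$\phi\circ J^{k-1}$. It gives a polynomial of degree at most $d_k$ that
approximates $s\mapsto\phi(G_s)$ on $[0,1]$ within $\delta_k$.
By~\eqref{eq:phiGs}, rescaling the variable completes the proof.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:ed}]
Only the lower bound needs proof. Write $\epsilon=e^{-\Delta}$ and
$d^*=\deg_\epsilon(\ED_{n,r,k})$. By Section~\ref{sec:adeg}, we may assume
that $6k\leq\Delta\leq n$ and $n\geq6912$. Set all columns but the first to
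zero, and set $k-1$ entries of the first column to $1$. The resulting function
is $1-\OR_{n-k+1}$, so~\eqref{eq:or} gives
\begin{equation}\label{eq:easy}
d^*=\Omega(\sqrt{n\Delta}).
\end{equation}
Put $r'=\min\{r,\lfloor n/6912\rfloor\}=\Theta(\min\{n,r\})$. It remains to
show that
\begin{equation}\label{eq:goal}
d^*=\Omega\bigl(\sqrt{nr'}\,(\Delta/r')^\alpha\bigr).
\end{equation}
If $r'\leq36^2k!\,\Delta$, this follows from~\eqref{eq:easy} because
$\alpha\leq1/2$. Assume from now on that $r'>36^2k!\,\Delta$.

Let $d=\max\{d^*,\lceil\Delta\rceil\}$, which is $O(d^*)$ by~\eqref{eq:easy},
and let $\nu=d/\sqrt{nr'}$. If $\nu>362^{-2^k}$, then~\eqref{eq:goal} holds
because $\Delta<r'$. Otherwise, apply Lemma~\ref{lem:iterate} to the
subfunction $\ED_{n,r',k}$, and then Lemma~\ref{lem:power} with $\gamma=1/k!$
and $R=r'$. The result is
\[
200^kr'\nu^{2-2^{1-k}}+2\Delta\geq\frac19\sqrt{\frac{r'\Delta}{k!}}.
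\]
By our assumption on $r'$, the term $2\Delta$ is at most half of the
right-hand side. Thus $\nu^{2-2^{1-k}}=\Omega(\sqrt{\Delta/r'})$. Since
$2-2^{1-k}=1/(2\alpha)$, we obtain $\nu=\Omega((\Delta/r')^\alpha)$, which
gives~\eqref{eq:goal}.
\end{proof}

\subsection{Inputs given as lists}

For a large range, restricting the domain to lists does not make the problem
easier. The proof combines Ambainis's symmetrization~\cite{Amb05} with padding
by singletons, as in~\cite{KMSS}.

\begin{prop}\label{prop:lists}
Let $k\geq2$ and $r\geq n$. The restriction of $\ED_{n,r,k}$ to matrices with
exactly one $1$ in each row has the same $\epsilon$-approximate degree as
$\ED_{n,r,k}$.
\end{prop}

\begin{proof}
Restriction cannot increase the approximate degree. Conversely, let $p$ be a
multilinear $\epsilon$-approximant of degree $d$ for the restriction. We may
drop the monomials with two variables from the same row. Consider a monomial
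with $\ell_j$ variables from column $j$, and put $\ell=\sum_j\ell_j$. Its
average over the lists with column sums $z$ is
$\prod_j\ell_j!\binom{z_j}{\ell_j}\big/\bigl(\ell!\binom n\ell\bigr)$.
Averaging also over permutations of the columns, we obtain a symmetric
polynomial $q$ of degree at most $d$ that approximates $\ed_k(z)$ within
$\epsilon$ whenever $|z|=n$.

Write $q$ as a polynomial in the power sums $S_\ell=\sum_jz_j^\ell$, of degree
at most $d$ when $S_\ell$ has weight $\ell$. Replacing each $S_\ell$ by
$S_\ell+n-|z|$ gives a polynomial $q'$ of degree at most $d$. Any
$z\in\NN^r_{\leq n}$ has at least $n-|z|$ zero coordinates. Changing that many
of them to $1$ gives a vector $z'$ with $|z'|=n$, $\ed_k(z')=\ed_k(z)$, and
$q(z')=q'(z)$. Thus $q'$, evaluated at the column sums, approximates
$\ED_{n,r,k}$ within $\epsilon$.
\end{proof}

\section{Surjectivity}\label{sec:surj}

A surjective input may have columns of any positive weight. We can therefore
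vary the probability of a zero column along a straight line of distributions,
while keeping many moments fixed.

\subsection{A signed measure with vanishing moments}

The following is a version of the dual polynomials for OR
in~\cite{Spa,BT,BKT}. We include a proof of the form that we need.

\begin{lem}\label{lem:omega}
There is an absolute constant $C\geq1$ with the following property. For every
integer $D\geq1$, some finitely supported $\omega\colon\NN\to\mathbb R$ is
orthogonal to all polynomials of degree at most $D$ and satisfies
\[
\omega(0)=1,\qquad\sum_{z\geq1}|\omega(z)|\,z\,e^{z/(2D)}\leq C.
\]
\end{lem}

\begin{proof}
Let $T=\{0,2,3\}\cup\{1^2,2^2,\dots,D^2\}$. For $z\in T$, let $\omega(z)$ be
proportional to $\prod_{t\in T\setminus\{z\}}(z-t)^{-1}$, scaled so that
$\omega(0)=1$. Put $\omega=0$ elsewhere. As a divided difference on $D+3$
points, $\omega$ annihilates polynomials of degree at most $D+1$. For
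$z\in\{2,3\}$,
\[
|\omega(z)|=\frac6z\prod_{j=1}^D\Bigl|1-\frac z{j^2}\Bigr|^{-1}=O(1).
\]
For $1\leq j\leq D$, the identity
$\prod_{0\leq i\leq D,\,i\neq j}|j^2-i^2|=\frac12(D+j)!\,(D-j)!$ gives
\[
|\omega(j^2)|=\frac{12}{|j^2-2|\,|j^2-3|}
\prod_{i=1}^j\Bigl(1-\frac{2i-1}{D+i}\Bigr)=O\bigl(j^{-4}e^{-j^2/(2D)}\bigr).
\]
The sum in the statement is therefore $O(1+\sum_jj^{-2})=O(1)$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:surj}]
Only the lower bound needs proof. Write $\epsilon=e^{-\Delta}$ and
$d^*=\deg_\epsilon(\SURJ_{n,r})$. We may assume that $6\leq\Delta\leq n$ and
that $n$ is large. Fixing $r-1$ columns to have a single $1$ each shows that
$\OR_{n-r+1}$ is a subfunction. So $d^*=\Omega(\sqrt{n\Delta})$
by~\eqref{eq:or}, and $d=\max\{d^*,\lceil\Delta\rceil\}$ is $O(d^*)$. It
remains to show that $d=\Omega(\sqrt n\,(r\Delta)^{1/4})$.

With $C$ as in Lemma~\ref{lem:omega}, put
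$r'=\min\{r,\lfloor\rho n/(24C)\rfloor\}=\Theta(r)$ and
$n'=n-r+r'\geq\rho n$. Fixing $r-r'$ columns to have a single $1$ each shows
that $\SURJ_{n',r'}$ is a subfunction. We may assume $r'\geq2C\Delta$ and
$d\leq n'/48$, since otherwise the desired bound already holds. Put
\[
\theta=\frac{12d}{n'},\qquad m=\frac{n'}{12r'}\geq2C,\qquad
D=\Bigl\lfloor\frac1{2\theta}\Bigr\rfloor\geq\frac{n'}{48d}.
\]
By symmetrization and Lemma~\ref{lem:averaging}, a moment polynomial $F$ of
weighted degree at most $d$ approximates $\E\surj(Z_1,\dots,Z_{r'})$ on
$\PP(\theta,m)$ within $2e^{-\Delta}\leq e^{-\Delta/2}$.

Take $\omega$ from Lemma~\ref{lem:omega}, and put
$W=\sum_{z\geq1}|\omega(z)|$. Then $W\leq C$, and $W\geq1$ because $\omega$
sums to zero. For $0\leq s\leq1/C$, let $G_s$ have mass $s$ at $0$ and mass
$|\omega(z)|/W+s\omega(z)$ at each $z\geq1$. The latter masses lie in
$[0,2|\omega(z)|]$, and all the masses together sum to $1$. Moreover,
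\[
\|G_s\|_\theta\leq1+\sum_{z\geq1}2|\omega(z)|\,\theta ze^{\theta z}
\leq1+2C\theta\leq e^{\theta m}.
\]
Thus $G_s\in\PP(\theta,m)$, and $F(G_s)$ approximates $(1-s)^{r'}$ on
$[0,1/C]$ within $e^{-\Delta/2}$.

The first $D$ moments of $G_s$ do not depend on $s$, and the others are affine
in $s$. Hence $F(G_s)$ has degree at most $d/D\leq48d^2/n'$ in $s$. By
Lemma~\ref{lem:power},
\[
\frac{48d^2}{n'}\geq\frac19\sqrt{\frac{r'\Delta}C},
\]
and so $d=\Omega(\sqrt n\,(r\Delta)^{1/4})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} S.~Aaronson and Y.~Shi, \emph{Quantum lower bounds for the
collision and the element distinctness problems}, J.~ACM 51 (2004).

\bibitem{Amb05} A.~Ambainis, \emph{Polynomial degree and lower bounds in
quantum complexity: Collision and element distinctness with small range},
Theory of Computing 1 (2005).

\bibitem{AKV} A.~Ambainis, M.~Kokainis, and J.~Vihrovs, \emph{Elementary
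proofs of quantum lower bounds for element distinctness, $k$-sum and
$k$-distinctness}, arXiv:2610.32693, 2026.

\bibitem{BBCMW} R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, and R.~de~Wolf,
\emph{Quantum lower bounds by polynomials}, J.~ACM 48 (2001).

\bibitem{Bel12} A.~Belovs, \emph{Learning-graph-based quantum algorithm for
$k$-distinctness}, FOCS 2012.

\bibitem{Bel26} A.~Belovs, \emph{Tight quantum lower bound for
$k$-distinctness}, arXiv:2604.05133, 2026.

\bibitem{BR} A.~Belovs and A.~Rosmanis, \emph{On the power of non-adaptive
learning graphs}, Computational Complexity 23 (2014).

\bibitem{BS} A.~Belovs and R.~\v Spalek, \emph{Adversary lower bound for the
$k$-sum problem}, ITCS 2013.

\bibitem{BCWZ} H.~Buhrman, R.~Cleve, R.~de~Wolf, and C.~Zalka, \emph{Bounds
for small-error and zero-error quantum algorithms}, FOCS 1999.

\bibitem{BKT} M.~Bun, R.~Kothari, and J.~Thaler, \emph{The polynomial method
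strikes back: Tight quantum query bounds via dual polynomials}, Theory of
Computing 16 (2020).

\bibitem{BT} M.~Bun and J.~Thaler, \emph{Dual lower bounds for approximate
degree and Markov--Bernstein inequalities}, Information and Computation 243
(2015).

\bibitem{KMSS} C.~Kayal, F.~Magniez, S.~Sen, and D.~Szab\'o, \emph{Quantum
query lower bounds from classical moment matching}, arXiv:2611.05117, 2026.

\bibitem{Kut} S.~Kutin, \emph{Quantum lower bound for the collision problem
with small range}, Theory of Computing 1 (2005).

\bibitem{LZ} Q.~Liu and M.~Zhandry, \emph{On finding quantum
multi-collisions}, EUROCRYPT 2019.

\bibitem{MTZ} N.~S.~Mande, J.~Thaler, and S.~Zhu, \emph{Improved approximate
degree bounds for $k$-distinctness}, TQC 2020; arXiv:2002.08389.

\bibitem{MP} M.~Minsky and S.~Papert, \emph{Perceptrons}, MIT Press, 1969.

\bibitem{NR} D.~J.~Newman and T.~J.~Rivlin, \emph{Approximation of monomials
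by lower degree polynomials}, Aequationes Mathematicae 14 (1976).

\bibitem{NS} N.~Nisan and M.~Szegedy, \emph{On the degree of Boolean functions
as real polynomials}, Computational Complexity 4 (1994).

\bibitem{RRSS} S.~Raskhodnikova, D.~Ron, A.~Shpilka, and A.~Smith,
\emph{Strong lower bounds for approximating distribution support size and the
distinct elements problem}, SIAM J.~Comput. 39 (2009).

\bibitem{She18} A.~A.~Sherstov, \emph{Algorithmic polynomials},
arXiv:1801.04607, 2018.

\bibitem{She22} A.~A.~Sherstov, \emph{The approximate degree of DNF and CNF
formulas}, STOC 2022; arXiv:2209.01584.

\bibitem{ST} A.~A.~Sherstov and J.~Thaler, \emph{Vanishing-error approximate
degree and QMA complexity}, arXiv:1909.07498, 2019.

\bibitem{Spa} R.~\v Spalek, \emph{A dual polynomial for OR}, arXiv:0803.4516,
2008.

\end{thebibliography}

\end{document}
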